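\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ls}{\lesssim}
\newcommand{\bw}{\bar w}
\newcommand{\dist}{\mathrm{dist}}

\numberwithin{equation}{section}

\begin{document}

\title{The Cauchy problem for the 3-D Vlasov-Poisson system\\ with point charges of arbitrary sign}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove existence and uniqueness, for data of any size, for the three-dimensional Vlasov-Poisson system coupled with finitely many point charges, each of which may attract or repel the plasma. The solution lasts as long as the charges stay apart. In particular it is global if they repel one another, or if there is only one. Smooth data give classical solutions. Existence holds for every bounded, compactly supported distribution, with no vacuum around the charges.
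\end{abstract}

\section{Introduction}

We consider a collisionless plasma in $\R^3$, with distribution $f=f(x,v,t)\ge0$, moving together with $N$ point particles of positions $\xi_\alpha$, masses $m_\alpha>0$ and charges $q_\alpha\in\R\setminus\{0\}$. With $K(x)=x/|x|^3$ and $\sigma=\pm1$, the equations are
\begin{equation}\label{system}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+(\sigma E+F)\cdot\nabla_vf=0,\\[2pt]
E=K*\rho,\qquad \rho=\int f\,dv,\qquad F=\sum_\alpha F_\alpha,\qquad F_\alpha=q_\alpha K(x-\xi_\alpha),\\[2pt]
\dot\xi_\alpha=\eta_\alpha,\qquad
m_\alpha\dot\eta_\alpha=q_\alpha E(\xi_\alpha,t)+\sigma\sum_{\beta\ne\alpha}q_\alpha q_\beta K(\xi_\alpha-\xi_\beta).
\end{cases}
\end{equation}
A charge is called \emph{attractive} if $q_\alpha<0$ and \emph{repulsive} otherwise. The choice $\sigma=1$, $q_\alpha<0$ describes electrons around nuclei. The choice $\sigma=-1$, $q_\alpha=-m_\alpha$ describes a self-gravitating gas around point masses. Collisions between the point particles will be excluded when
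\begin{equation}\label{sign}
N=1,\qquad\text{or}\qquad \sigma q_\alpha q_\beta>0\quad\text{for all }\alpha\ne\beta .
\end{equation}

Without charges, global solutions were constructed in \cite{Pf,Sh,LP}, and uniqueness for bounded densities was proved in \cite{Lo}. The plasma-charge model was introduced in two dimensions in \cite{CM}. In three dimensions, Marchioro, Miot and Pulvirenti \cite{MMP} proved global existence and uniqueness when $\sigma=q_\alpha=m_\alpha=1$ and $f_0$ is bounded, compactly supported and zero near the charges. They left two problems open: data without this vacuum, and attractive charges.

For a single repulsive charge, weak solutions without vacuum were obtained in \cite{DMS,WZ,Wa}, and Lagrangian ones in \cite{CLS}. Much less is known about attraction. In two dimensions there is an existence theorem without uniqueness \cite{CMMP}; see also \cite{CZW} on weak solutions. In three dimensions the nonlinear results of \cite{CL,KW} concern small, spherically symmetric data, and the global classical problem is described as open in \cite{Wu}. The difficulty is that plasma particles now come arbitrarily close to a charge. Their velocities and the density are unbounded, and the force has no useful Lipschitz bound along the trajectories.

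\medskip

Here we solve the three-dimensional attractive problem. Theorem~\ref{thm:unique} extends the existence and uniqueness theorem of \cite{MMP} to all signs and masses, for a class of data larger than theirs. The solution is global under \eqref{sign}, and in general it can end only if the distance between the charges fails to stay bounded below. Theorem~\ref{thm:classical} shows that it is classical for $C^1$ data. Theorem~\ref{thm:exist} gives existence with no vacuum hypothesis, again for all signs and all $N$. We do not prove uniqueness in this last generality.

Several ingredients are borrowed. The energy of a particle in the frame of a charge, and its combination with short time steps and virial identities, come from \cite{CM,MMP}. Our bound on the field rests on the kinetic Morawetz multiplier (see \cite{Pe}), centred here on a moving point. Space-time density bounds for groups of trajectories, obtained by another method, are used in \cite{Ka,Wa}. For uniqueness we use a weighted form of Loeper's inequality \cite{Lo}, and we describe close encounters by Kepler elements. The latter device is classical in celestial mechanics and underlies the action-angle analysis of \cite{PWY,KW}. The main new step is the comparison of two trajectories through an arbitrarily close encounter (Proposition~\ref{prop:compare}).

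\medskip

Section~\ref{sec:prelim} contains the definitions and the basic estimates. Existence is proved in Section~\ref{sec:exist}, uniqueness in Section~\ref{sec:unique} and regularity in Section~\ref{sec:classical}. Section~\ref{sec:final} discusses the limits of the results.

\section{Preliminaries and general strategy}\label{sec:prelim}

The initial positions $\xi_{\alpha0}$ are always distinct, and the initial velocities $\eta_{\alpha0}$ are arbitrary. A \emph{weak solution} on $[0,T]$ consists of $f\ge0$, weakly continuous in time, and of curves $\xi_\alpha\in W^{2,1}(0,T)$ which never meet, such that
\[
\sup_t\Big(\|f(t)\|_{L^1\cap L^\infty}+\int|v|^2f\,dx\,dv\Big)<\infty,\qquad
\int_0^T\!\!\int\frac{\rho(x,t)}{|x-\xi_\alpha(t)|^2}\,dx\,dt<\infty .
\]
The Vlasov equation is required in distributions on $\R^6\times(0,T)$, and the equations of the charges almost everywhere. The solution is \emph{strong} if moreover $\rho\in L^\infty([0,T],L^p)$ for some $p>3$. The solutions of \cite{MMP} correspond to $p=\infty$. A solution on $[0,T^*)$ is a solution on every $[0,T]$ with $T<T^*$.

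The hypotheses on the data involve the pointwise energy
\begin{equation}\label{h0}
h(x,v,t)=\frac12|v-\eta_\alpha(t)|^2+\frac{q_\alpha}{|x-\xi_\alpha(t)|},\qquad \xi_\alpha(t)\text{ the charge nearest to }x .
\end{equation}

We shall also use the regularized system, in which $K$ is replaced everywhere by $x/|x|_\eps^3$, where $|x|_\eps=(|x|^2+\eps^2)^{1/2}$. In the rest of this section $0<\lambda\le1/4$ and $0\le\eps\le\lambda$. We assume that
\begin{equation}\label{standing}
|\xi_\alpha-\xi_\beta|\ge5\lambda\quad(\alpha\ne\beta),\qquad
\|f\|_{L^1\cap L^\infty}+\int|v|^2f+\sum_\alpha|\eta_\alpha|\le C .
\end{equation}
Constants, including those implied by $\ls$, may depend on these bounds and on the parameters of the system, but never on $\eps$. We put
\[
r(x,t)=\min\big(1,\min_\alpha|x-\xi_\alpha(t)|_\eps\big),\qquad w=r^{-1/2},
\]
\[
\cE[\tilde\rho](x)=\int\frac{\tilde\rho(y)}{|x-y|_\eps^2}\,dy,\qquad
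\cE=\cE[\rho],\qquad a(t)=1+\sum_\alpha\cE(\xi_\alpha(t),t).
\]
Thus $|E|\le\cE$ and $|\dot\eta_\alpha|+\int\rho|F|\ls a$. The usual interpolation $\|\rho\|_{5/3}\ls(\int|v|^2f)^{3/5}$, together with the H\"older and Hardy-Littlewood-Sobolev inequalities, gives
\begin{equation}\label{basic}
\|\rho\|_{5/3}+\int\frac{\rho}{r}+\int\rho\,\cE\ls1 .
\end{equation}

It is convenient to smooth out \eqref{h0}. Let $\chi$ be a smooth cutoff equal to $1$ on $B(0,\lambda)$ and supported in $B(0,2\lambda)$, and let $\chi_\alpha=\chi(x-\xi_\alpha)$. From now on
\begin{equation}\label{h}
h=\frac12|v-U|^2+\sum_\alpha\frac{q_\alpha}{|x-\xi_\alpha|_\eps},\qquad U=\sum_\alpha\chi_\alpha\eta_\alpha .
\end{equation}
For $\eps=0$ this changes $1+|h|$ only by a bounded factor. We have $|v|\ls|h|^{1/2}+w$ and $\int|h|f\ls1$. Along a trajectory $\dot X=V$, $\dot V=\sigma E+F$,
\[
\dot h=(V-U)\cdot\Big(\sigma E-\sum_\alpha\chi_\alpha\dot\eta_\alpha-\sum_\alpha\big((V-\eta_\alpha)\cdot\nabla\chi_\alpha\big)\eta_\alpha\Big)+\sum_\alpha F_\alpha\cdot(\eta_\alpha-U).
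\]
The last sum is bounded, because $U=\eta_\alpha$ near $\xi_\alpha$. Hence
\begin{equation}\label{hdot}
|\dot h|\ls u\,\big(\cE(X)+a+u\big),\qquad u:=|V|+w(X).
\end{equation}

\begin{prop}\label{prop:static}
Fix $t$, and let $0\le\tilde f\le f$ have density $\tilde\rho$.
\begin{enumerate}
\item[(i)] Suppose $\tilde f$ is supported in $\{|h|\le P^2\}$, $P\ge1$. Then for each $x$ its support in $v$ meets every line in a set of length at most $4P$. Moreover, for $s\le1$,
\[
\tilde\rho\ls P^3+P^2w,\qquad
\int_{|x-y|\le s}\frac{\tilde\rho(y)}{|x-y|^2}\,dy\ls P^3s+P^2s^{1/2},\qquad
\cE[\tilde\rho]\ls P^{4/3}.
\]
\item[(ii)] If $\tilde f$ is supported in $\{h\le0\}$, then $\cE[\tilde\rho]\ls w$.
\end{enumerate}
\end{prop}

\begin{proof}
In (i), $|v-U|^2$ lies in an interval of length $4P^2$ and $|v-U|\ls P+w$. This gives the assertion on lines and the bound on $\tilde\rho$. The local bound follows from $|y-\xi|^{-1/2}|x-y|^{-2}\le|y-\xi|^{-5/2}+|x-y|^{-5/2}$. By \eqref{basic} the region $|x-y|>s$ contributes $O(s^{-4/5})$ to $\cE[\tilde\rho]$, and we take $s=P^{-5/3}$.

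In (ii) we have $\tilde\rho\ls w^3$. The mass is bounded, and $\int|y|_\eps^{-3/2}|x-y|_\eps^{-2}dy\ls|x|_\eps^{-1/2}$.
\end{proof}

Near an attractive charge the energy bounds neither $|V|$ nor $1/r$. It does bound their time averages.

\begin{lemma}\label{lem:virial}
Fix $0\le b<1/2$. Let a trajectory satisfy $|h|\le P^2$, $P\ge1$, on an interval $J$, and set $\cA=\int_J(|E(X)|+a)\,dt$. Then
\begin{equation}\label{vir1}
\int_Jr^{-1-b}\,dt\ls P+P^{2+2b}|J|+\cA,\qquad \int_Ju^2\,dt\ls P+P^2|J|+\cA .
\end{equation}
If in addition $h\ge P^2/16$ on $J$ and $P$ is large, then
\begin{equation}\label{vir2}
\int_J|F(X)|\min(1,P^2r)^{1-b}\,dt\ls P+P^2|J|+\cA .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu=-q_\alpha>0$, $x=X-\xi_\alpha$ and $v=V-\eta_\alpha$. For $|x|\le2\lambda$ we have $\dot v=-\mu x/r^3+g$, with $|g|\ls|E(X)|+a$. For $|x|\le\lambda$ we also have $|v|^2=2h+2\mu/r+O(1)$. If $\psi(r)>0$ is nonincreasing, then
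\begin{equation}\label{mult}
\frac d{dt}\big(\psi\,x\cdot v\big)\ge(r\psi)'|v|^2-\frac{\mu\psi}r-r\psi|g| .
\end{equation}
We integrate the derivative of $\chi(x)\psi\,x\cdot v$ for two choices of $\psi$. In both cases this quantity is $O(P)$, and its derivative is $O(P^2+|g|)$ when $\lambda\le|x|\le2\lambda$.

For $\psi=r^{-b}$ and $|x|\le\lambda$, the right side of \eqref{mult} is at least
\[
(1-2b)\mu r^{-1-b}-CP^2r^{-b}-|g|\ge c\,r^{-1-b}-CP^{2+2b}-|g| .
\]
At distance more than $\lambda$ from the attractive charges we have $1/r\ls P^2$. This proves the first bound in \eqref{vir1}. The second follows with $b=0$.

For \eqref{vir2} take $r\psi=(z/(1+z))^{1-b}$, where $z=cP^2r$. Then $(r\psi)'=(1-b)\psi/(1+z)$. For small $c$ we have $|v|^2\ge2\mu(1+z)/r$, so the right side of \eqref{mult} is at least $(1-2b)\mu\psi/r-|g|$. This controls the attractive forces.

Near a repulsive charge, $|v|\ls P$ and $\frac{d^2}{dt^2}|x|\ge|F_\alpha|-|g|$ in distributions, as in \cite[Lemma 1]{MMP}. There we use $\chi(x)\,x\cdot v/|x|$ in the same way.
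\end{proof}

The strategy is as follows. Suppose that most of the plasma has $|h|\ls Q^2$. By \eqref{hdot} and \eqref{vir1}, we need the quadratic mean of the field along trajectories. We show that it is $O(Q\log Q)$, instead of the static $O(Q^{4/3})$. Doubling $Q$ then takes a time at least $c/\log Q$, which prevents blow-up.

For uniqueness, positions and velocities are poor variables near an attractive charge, and we compare Kepler elements instead. They are amplified only once during an encounter, by a power of a logarithm. The difference of the forces on a charge is never estimated pointwise; we use the balance of momentum in its place.

\section{The existence problem}\label{sec:exist}

\begin{thm}\label{thm:exist}
Let $0\le f_0\in L^1\cap L^\infty$ satisfy
\[
\int\big(|v|^2+|h(x,v,0)|^k\big)f_0\,dx\,dv<\infty\qquad\text{for some }k>5/2 .
\]
Then \eqref{system} has a weak solution with these data on an interval $[0,T^*)$, $T^*>0$, such that
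\begin{equation}\label{alternative}
T^*=\infty\qquad\text{or}\qquad\liminf_{t\to T^*}\ \min_{\alpha\ne\beta}|\xi_\alpha(t)-\xi_\beta(t)|=0 .
\end{equation}
Under \eqref{sign}, $T^*=\infty$. The moment $\int|h|^kf$ is locally bounded on $[0,T^*)$.

If $h$ is bounded on $\{f_0>0\}$, then it is bounded on $\{f(t)>0\}$, locally uniformly in $t$. Under \eqref{sign} the bound is $\exp(Ce^{Ct})$.
\end{thm}

Every bounded, compactly supported $f_0\ge0$ is admissible, since $|x|^{-k}$ is locally integrable for $k<3$.

We solve the regularized system with $f_0$ restricted to the set where $|x|+|v|\le1/\eps$ and $\min_\alpha|x-\xi_{\alpha0}|\ge\sqrt\eps$. On this set the regularization changes $h(\cdot,\cdot,0)$ by $O(1)$. The kernel is smooth, bounded and Lipschitz. The standard contraction argument therefore gives a global solution, transported by a measure-preserving flow, which conserves
\[
\frac12\int|v|^2f+\sum_\alpha\Big(\frac{m_\alpha}2|\eta_\alpha|^2+\int\frac{q_\alpha\rho}{|x-\xi_\alpha|_\eps}\Big)+\frac\sigma2\iint\frac{\rho(x)\rho(y)}{|x-y|_\eps}+\frac\sigma2\sum_{\alpha\ne\beta}\frac{q_\alpha q_\beta}{|\xi_\alpha-\xi_\beta|_\eps}.
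\]
The terms containing $\rho$ are $O\big((\int|v|^2f)^{1/2}\big)$, because $\|\rho*|x|^{-1}\|_\infty\ls\|\rho\|_1^{1/6}\|\rho\|_{5/3}^{5/6}$.

Take $5\lambda$ below the initial distances between the charges, and let $T^\eps_\lambda$ be the first time at which one of these distances equals $5\lambda$. Then \eqref{standing} holds up to $T^\eps_\lambda$, uniformly in $\eps$. Under \eqref{sign} the terms of the last sum are positive, hence bounded, and $T^\eps_\lambda=\infty$ if $\lambda$ and $\eps$ are small. Until Section~\ref{sec:limit}, all times lie in $[0,T^\eps_\lambda)$.

We measure the distribution of the energies by the condition
\begin{equation}\tag{$\mathrm T_Q$}
\int\big(Q^{-2}|h|-1\big)_+^k\,f\,dx\,dv\le Q^{-3}.
\end{equation}
Since $2k>3$, it holds at $t=0$ for $Q$ large, uniformly in $\eps$. For the same reason it implies $(\mathrm T_{Q'})$, with strict inequality, for $Q'>Q$. We fix $0<\gamma\le1/4$ with $2k\ge5+8\gamma$.

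\begin{prop}\label{prop:growth}
Let $Q(t)=\exp(Ce^{Ct})$, with $C$ large and independent of $\eps$. Then $(\mathrm T_{Q(t)})$ holds at time $t$, and $|h(t)|\le Q(t)^2(1+|h(0)|)$ along every trajectory.
\end{prop}

This is a consequence of the following short-time estimate.

\begin{prop}\label{prop:short}
There is $c_0>0$ with the following property. Let $Q$ be large, and let $(\mathrm T_Q)$ hold on an interval $I$ with $|I|\le c_0/Q$. Then
\begin{equation}\label{short1}
\int_Ia^2\,dt\ls Q\log^2Q,\qquad
\int_I\int_{|h|>\theta^2Q^2}|F|f\,dx\,dv\,dt\ls\theta^{-\gamma}\quad(\theta=2,4,8,\dots).
\end{equation}
If a trajectory satisfies $P^2\le|h|\le2P^2$ on $I$, with $Q/4\le P\le Q$ or $P\ge Q^{4/3}$, then
\begin{equation}\label{short2}
\int_I|\dot h|\,dt\ls P^2\,\frac{\log Q}{Q}.
\end{equation}
\end{prop}

Let us deduce Proposition~\ref{prop:growth}. Suppose $(\mathrm T_Q)$ holds on an interval of length at most $c_1/\log Q$. We claim that, in this interval, $|h|$ cannot go from $P^2$ to $2P^2$ along a trajectory if $P\ge Q/4$.

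Otherwise it does so on a subinterval where $P^2\le|h|\le2P^2$. Set $Q'=P$ if $Q<P<Q^{4/3}$, and $Q'=Q$ in the other cases. Cut the subinterval into pieces of length at most $c_0/Q'$, and apply \eqref{short2} with $Q'$. We get $P^2\ls(c_1+Q^{-1}\log Q)P^2$, which is false for $c_1$ small and $Q$ large.

Now let $(\mathrm T_Q)$ hold at time $t_0$. For $0\le t-t_0\le c_1/\log(4Q)$, and as long as $(\mathrm T_{4Q})$ holds, the claim gives
\[
|h(t)|\le2\max\big(Q^2,|h(t_0)|\big)
\]
along every trajectory. The left side of $(\mathrm T_{4Q})$ is then at most $8^{-k}Q^{-3}<(4Q)^{-3}$. By continuity, $(\mathrm T_{4Q})$ persists on the whole interval.

We iterate with $Q_n=4^nQ_0$. The first $n$ steps cover a time $\sum_{j=1}^nc_1/\log Q_j\ge c\log n-C$, and during this time $|h|\le16^n\max(Q_0^2,|h(0)|)$. Proposition~\ref{prop:growth} follows.

\subsection{A preliminary estimate}

For a Lipschitz curve $Y$, let $\|\dot Y\|_{BV}$ be the sum of $\sup|\dot Y|$ and the total variation of $\dot Y$.

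\begin{lemma}\label{lem:morawetz}
Let $\tilde f$ be the part of $f$ carried by a measurable set of trajectories along which $|h|\ls P^2$ on an interval $J$. Let $m$ be its mass and $\tilde\rho$ its density, and put
\[
\cN=\sup_J\int|v|\tilde f+\int_J\!\int\tilde\rho\,(|E|+|F|).
\]
Then for every Lipschitz curve $Y$ and every $0<s\le1/4$,
\[
\int_J\sup_{|y-Y(t)|\le s}\cE[\tilde\rho](y,t)^2\,dt\ls|J|\big(P^3s+P^2s^{1/2}+m\big)^2+P\,|\log s|\,\big(\cN+m\|\dot Y\|_{BV}\big).
\]
\end{lemma}

\begin{proof}
Let $n=(x-Y)/|x-Y|$ and $\Pi(x,t)=\int|(v-\dot Y)\wedge n|^2\tilde f\,dv$. Along a trajectory we have, in distributions,
\[
\frac{d^2}{dt^2}|X-Y|\ge\frac{|(V-\dot Y)\wedge n|^2}{|X-Y|}-|\dot V|-|\ddot Y| .
\]
(Differentiate $|X-Y|_\delta$ and let $\delta\to0$.) Integration in time and over the trajectories gives
\begin{equation}\label{mor}
\int_J\!\int\frac{\Pi}{|x-Y|}\,dx\,dt\ls\cN+m\|\dot Y\|_{BV}.
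\end{equation}
By Proposition~\ref{prop:static}, the velocities of the support with $|(v-\dot Y)\wedge n|\le z$ fill a volume $O(Pz^2)$. So $\tilde\rho\ls Pz^2+z^{-2}\Pi$ for all $z>0$, that is, $\tilde\rho^2\ls P\,\Pi$. By Cauchy-Schwarz,
\[
\Big(\int_{2s<|x-Y|<1}\frac{\tilde\rho}{|x-Y|^2}\,dx\Big)^2\ls P\,|\log s|\int\frac{\Pi}{|x-Y|}\,dx .
\]
In this region $|x-y|\ge|x-Y|/2$. The regions $|x-Y|\le2s$ and $|x-Y|\ge1$ contribute $O(P^3s+P^2s^{1/2})$ and $O(m)$ to $\cE[\tilde\rho](y)$. We conclude by \eqref{mor}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:short}}

Write $\cE=\cE_0+\cE_++\cE_-$, the three terms being generated by the parts of $f$ where $|h|\le4Q^2$, $h>4Q^2$ and $h<-4Q^2$. By Proposition~\ref{prop:static},
\begin{equation}\label{crude}
\cE_0\ls Q^{4/3},\qquad\cE_-\ls w .
\end{equation}
Let $\|\cdot\|$ be the norm of $L^2(I)$. We assume provisionally that
\begin{equation}\label{boot}
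\|a\|^2\le Q^{5/3},\qquad\|\cE_+(Y)\|^2\le Q^{5/3}+Q^{1/2}\|\dot Y\|^2\quad\text{for all }Y\in H^1(I,\R^3).
\end{equation}
The constants below do not depend on $c_0\le1$.

\medskip\noindent\emph{Step 1: stability of the energy.}
Consider a trajectory with $|h|\le P^2$ on $I$, where $P\ge Q^{2/3}$. By \eqref{crude} and \eqref{boot}, $\|\cE(X)+a\|\ls Q^{5/6}+Q^{1/4}\|u\|$. Inserting this in \eqref{vir1}, we find
\begin{equation}\label{uA}
\cA\ls Q^{1/3}+Q^{-1/4}\|u\|,\qquad\|u\|^2\ls P+P^2/Q .
\end{equation}
In particular $\cA\ls P$. By \eqref{hdot},
\[
\int_I|\dot h|\ls Q^{5/6}\|u\|+Q^{1/4}\|u\|^2\ls Q^{-1/6}P^2 .
\]
Hence, if $|h|\ge Q^{3/2}$ at some time of $I$, then $h$ keeps its sign on $I$ and varies by at most a factor $2$.

\medskip\noindent\emph{Step 2: the tails.}
For $\theta=2,4,8,\dots$ let $P=\theta Q$. Let $\rho^\pm_\theta$ be the density carried by the trajectories for which $P^2<\pm h\le4P^2$ at some time of $I$. They satisfy $P^2/2\le\pm h\le8P^2$ on $I$. By $(\mathrm T_Q)$ their mass is $m\ls Q^{-3}\theta^{-2k}$.

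The density $\rho_\theta^-$ lives where $r\ls P^{-2}$, so $\rho^-_\theta\ls P^2w$. Splitting at $r=s$ and using Cauchy-Schwarz in the region $r>s$, we obtain
\[
\Big(\int\frac{\rho_\theta^-}{r^2}\Big)^2\ls P^4s+s^{-\gamma}\int(\rho_\theta^-)^2r^{-1+\gamma}\ls P^4s+s^{-\gamma}P^2\int\rho_\theta^-\,r^{-3/2+\gamma}.
\]
By \eqref{vir1} with $b=1/2-\gamma$, the time integral of the last integral is $O(mP^{3-2\gamma}/Q)$. The choice $s=P^{-2}\theta^{-4}$ gives
\begin{equation}\label{neg}
\Big\|\int\frac{\rho_\theta^-}{r^2}\Big\|^2\ls Q\big(\theta^{-2}+\theta^{5+4\gamma-2k}\big)\ls Q\,\theta^{-2\gamma}.
\end{equation}
Summing the norms over $\theta$, we get $\|\cE_-(\xi_\alpha)\|^2\ls Q$.

For $\rho^+_\theta$ we split at $r=P^{-2}\theta^{-4-2\gamma}$. We use Proposition~\ref{prop:static} inside, and \eqref{vir2} with $b=1/2-\gamma$ outside:
\begin{equation}\label{pos}
\int_I\!\int\rho^+_\theta|F|\ls\theta^{-1-\gamma}+\theta^{(4+2\gamma)(1/2+\gamma)}\,\frac{mP^2}Q\ls\theta^{-1-\gamma}.
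\end{equation}
The second estimate in \eqref{short1} follows from \eqref{neg} and \eqref{pos}. For this group the other terms of $\cN$ are $O(m^{1/2}+mP)$, by the bound on the kinetic energy and $\cA\ls P$. Thus $\cN\ls\theta^{-1-\gamma}$.

Let $Y\in H^1(I,\R^3)$ and $s=Q^{-2}\theta^{-4-2\gamma}$. Cut $Y$ into arcs of length $s/2$. Let $\tilde Y$ interpolate linearly between their endpoints, and be constant on the last, incomplete arc. Then $|Y-\tilde Y|\le s$. On the time interval $J$ of a complete arc, Cauchy-Schwarz gives
\[
|\dot{\tilde Y}|\le\frac{s}{2|J|}\le\frac2s\int_J|\dot Y|^2 .
\]
Hence $\|\dot{\tilde Y}\|_{BV}\ls s^{-1}\|\dot Y\|^2$. Lemma~\ref{lem:morawetz}, applied to $\tilde Y$, yields
\[
\|\cE[\rho_\theta^+](Y)\|^2\ls Q\theta^{-2\gamma}+\log(\theta Q)\big(Q\theta^{-\gamma}+\theta^{5+2\gamma-2k}\|\dot Y\|^2\big).
\]
Summing the norms over $\theta$, we arrive at
\begin{equation}\label{Eplus}
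\|\cE_+(Y)\|^2\ls\log Q\,\big(Q+\|\dot Y\|^2\big).
\end{equation}

\medskip\noindent\emph{Step 3: the bulk and the charges.}
By Proposition~\ref{prop:static}, the region $|h|\le Q^{3/2}$ contributes $O(Q)$ to $\cE_0$. Consider the trajectories with $Q^{3/2}\le|h|\le4Q^2$ at some time of $I$. By Step 1 they satisfy $Q^{3/2}/2\le|h|\le8Q^2$ on $I$, so their mass is $O(Q^{-3/2})$. By \eqref{basic} they have $\cN\ls1+\int_Ia$.

Fix $C_1$ such that $h\le-Q^2/16$ implies $r\le C_1Q^{-2}$. For an interval $J\subset I$ and a curve $Y$ on $J$ with $\|\dot Y\|_{BV}\ls Q$, Lemma~\ref{lem:morawetz} gives
\begin{equation}\label{bulk}
\int_J\sup_{|y-Y|\le C_1Q^{-2}}\cE_0(y)^2\,dt\ls Q\log Q\,\Big(1+\int_Ia\Big).
\end{equation}
By \eqref{boot} we may take $Y=\xi_\alpha$. Together with Step 2 this gives
\[
\|a\|^2\ls Q\log Q\,\big(1+Q^{-1/2}\|a\|\big),
\]
and so $\|a\|^2\ls Q\log^2Q$. The right side of \eqref{bulk} is therefore $O(Q\log^2Q)$.

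For large $Q$, this bound and \eqref{Eplus} give \eqref{boot} with $Q^{5/3}/2$ in place of $Q^{5/3}$. Since $\cE\ls\eps^{-2}$, \eqref{boot} holds on intervals of length $c\eps^4$. For the same reason, the improved bounds on an interval imply \eqref{boot} on an interval longer by $c\eps^4$. After finitely many extensions, \eqref{boot} holds on all of $I$. This proves \eqref{short1}.

\medskip\noindent\emph{Step 4: proof of \eqref{short2}.}
We have $\|u\|^2\ls P^2/Q$. In view of \eqref{hdot}, \eqref{short1}, \eqref{crude} and \eqref{Eplus}, it remains to show that
\[
\|\cE_0(X)\|^2\ls P^2Q^{-1}\log^2Q .
\]
For $P\ge Q^{4/3}$ this follows from \eqref{crude}. Let $Q/4\le P\le Q$. If $h<0$, then $X$ stays within $C_1Q^{-2}$ of a charge, and we use \eqref{bulk} with $Y=\xi_\alpha$.

Let finally $h>0$. By \eqref{uA}, $\cA\ls Q^{1/3}$, and each $X-\xi_\alpha$ moves by $O(c_0^{1/2})$ during $I$. We choose $c_0$ so that this is less than $\lambda/2$. Suppose that $X$ comes within $Q^{-2/3}$ of an attractive charge. Then it stays within $\lambda$ of that charge on $I$. In the notation of \eqref{mult}, with $\psi=1$, we get for $t<t'$
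\[
(x\cdot v)(t')-(x\cdot v)(t)\ge cQ^2(t'-t)-CQ^{1/3}.
\]
Moreover $|x\cdot v|\ls Q^{1/3}$ whenever $|x|\le Q^{-2/3}$. All such times therefore lie in one interval of length $O(Q^{-5/3})$. On it, $\int\cE_0(X)^2\,dt\ls Q$ by \eqref{crude}.

The rest of $I$ consists of at most two intervals, on which $Q^2r\gtrsim1$. On them $|V|\ls Q$, and $\int|\dot V|\ls Q$ by \eqref{vir2}. So \eqref{bulk} applies with $Y=X$. \qed

\subsection{Proof of Theorem \ref{thm:exist} completed}\label{sec:limit}

Take a sequence $\eps\to0$ along which $T^\eps_\lambda\to T_\lambda\in(0,\infty]$ for every small $\lambda$ of the form $1/n$. Put $T^*=\sup T_\lambda$ and let $T<T^*$.

By Propositions~\ref{prop:growth} and \ref{prop:short}, the $\eta^\eps_\alpha$ are bounded in $H^1(0,T)$. By the equation, the $f^\eps$ are equicontinuous in time with values in distributions. After a diagonal extraction, $\xi^\eps_\alpha\to\xi_\alpha$ in $C^1([0,T])$ and $f^\eps(t)\rightharpoonup f(t)$ weakly-$*$ for every $t$. The bound on the kinetic energy gives $\rho^\eps(t)\rightharpoonup\rho(t)$ in $L^{5/3}$. The kernel is small in $L^1$ near the origin and converges in $L^{5/2}$ away from it. Hence $E^\eps\to E$ and $F^\eps\to F$ in $L^1_{\rm loc}$, and the Vlasov equation passes to the limit.

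Now apply \eqref{short1}, with $Q=Q(T)$, on finitely many intervals, and apply Proposition~\ref{prop:static} to the region $|h|\le\theta^2Q^2$. For small $s$ we obtain
\[
\int_0^T\!\!\int_{|x-\xi^\eps_\alpha|<s}\rho^\eps|F^\eps_\alpha|\,dx\,dt\le C_T\big(\theta^{-\gamma}+\theta^3s^{1/2}\big).
\]
The left side thus tends to $0$ with $s$, uniformly in $\eps$. It follows that $\rho|x-\xi_\alpha|^{-2}$ is integrable and that $E^\eps(\xi^\eps_\alpha)\to E(\xi_\alpha)$ in $L^1(0,T)$. So the limit is a weak solution. The bounds involving $h$ follow from Proposition~\ref{prop:growth}, because $h^\eps\to h$ locally uniformly away from the charges.

Suppose $T^*<\infty$. The velocities of the charges are bounded up to each $T^\eps_\lambda$. Hence $T_\lambda$ increases strictly as $\lambda$ decreases, and the least distance between the charges at time $T_\lambda$ is $5\lambda$. This proves \eqref{alternative}. \qed

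\section{The case of bounded energies}\label{sec:unique}

\begin{thm}\label{thm:unique}
Let $0\le f_0\in L^1\cap L^\infty$, and assume that $h(\cdot,\cdot,0)$ is bounded on $\{f_0>0\}$. Then \eqref{system} has a strong solution on an interval $[0,T^*)$ satisfying \eqref{alternative}, with $T^*=\infty$ under \eqref{sign}. On every $[0,T]$, $T<T^*$, it is the only strong solution with these data.

Moreover $\xi_\alpha\in C^2$, the plasma is transported along trajectories which avoid the charges, and on $[0,T]$
\[
\rho(x,t)\le C_T\Big(1+\sum_\alpha|x-\xi_\alpha(t)|^{-1/2}\Big).
\]
\end{thm}

The hypothesis holds whenever $f_0$ is bounded, compactly supported and zero near the charges, which is the assumption of \cite{MMP}. It also allows the plasma to touch the attractive charges.

By Proposition~\ref{prop:static}, such data have finite kinetic energy, and the solution of Theorem~\ref{thm:exist} satisfies $\rho\ls w$. Hence $\rho\in L^\infty([0,T],L^p)$ for $1\le p<6$, and this solution is strong. The main task is uniqueness. From now on $\eps=0$, and constants may depend on the bounds of the solutions considered.

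\subsection{Preliminary estimates}

\begin{lemma}\label{lem:structure}
Consider a strong solution on $[0,T]$, with data as in Theorem~\ref{thm:unique}. Along any trajectory, $1+|h|$ varies by at most a bounded factor. For $f_0$-almost every initial point there is a unique trajectory on $[0,T]$, and it avoids the charges. The measure $f(t)$ is the image of $f_0$ by this flow, and $\rho\ls w$. Finally, for every $\Lambda\ge1$,
\begin{align}
|E(x,t)-E(y,t)|&\ls w(x,t)\big(\Lambda|x-y|+e^{-\Lambda}\big),\label{loglip}\\
|E(x,t)-E(y,t')|&\ls|x-y|^{1/2}+|t-t'|^{1/3}.\label{holder}
\end{align}
\end{lemma}

\begin{proof}
Since $p>3$, $\cE$ and $a$ are bounded. Let a trajectory avoid the charges on a compact interval $J$, and put $P^2=1+\sup_J|h|$. By \eqref{hdot} and \eqref{vir1}, $\int_J|\dot h|\ls P+P^2|J|$. Thus $P^2\ls1+\inf_J|h|$ if $|J|$ is small, and the first claim follows by iteration.

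We use the superposition principle \cite{AC}: a weakly continuous curve of finite nonnegative measures solving $\partial_t\mu+\mathrm{div}(b\mu)=0$, with $\int_0^T\!\int|b|\,d\mu_t\,dt<\infty$, is the family of time marginals of a measure on absolutely continuous integral curves of $b$. It applies to $f$, and almost all the curves satisfy $\int r^{-2}dt<\infty$. Since $X-\xi_\alpha$ is Lipschitz on each curve, these curves avoid the charges. Hence $h$ is bounded on $\{f(t)>0\}$. Proposition~\ref{prop:static} then gives $\rho\ls w$ and $\int|v|f\,dv\ls w^2$.

For $s\le1$, let $E^s$ be the field obtained by cutting off $K$ smoothly inside $B(0,s)$. For $j=1,2$, the mean of $w^j$ on $B(x,s)$ is $O(\min(w(x),s^{-1/2})^j)$. A dyadic decomposition and the continuity equation give, at all points of $B(x,s)$,
\begin{equation}\label{Es}
\begin{gathered}
|E-E^s|\ls\min\big(s\,w(x),s^{1/2}\big),\qquad|\partial_tE^s|\ls s^{-1},\\
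|\nabla E^s|\ls\min\big(w(x)(1+|\log s|),s^{-1/2}\big).
\end{gathered}
\end{equation}
We take $s=|x-y|$ or $s=|t-t'|^{2/3}$, and use $s(1+|\log s|)\le\Lambda s+e^{-\Lambda}$. This gives \eqref{loglip} and \eqref{holder}. In particular the force is log-Lipschitz away from the charges, so trajectories are unique there.
\end{proof}

Estimate \eqref{holder} also shows that $\xi_\alpha\in C^2$.

We now consider only trajectories on which $|h|$ is below a fixed constant. We fix a small radius $r_0\le\lambda$, depending on this constant. Such trajectories stay at distance more than $r_0$ from the repulsive charges. Within distance $r_0$ of an attractive charge, $x=X-\xi_\alpha$ solves
\begin{equation}\label{kepler}
\ddot x=-\mu K(x)+G(x,t),\qquad\mu=-q_\alpha,\qquad G=\Big(\sigma E+\sum_{\beta\ne\alpha}F_\beta\Big)(\xi_\alpha+x,t)-\dot\eta_\alpha .
\end{equation}
The field $G$ is bounded and satisfies \eqref{holder}.

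\begin{lemma}\label{lem:passage}
Suppose $0<r\le r_0$ along a solution of \eqref{kepler} on a compact interval, and let $r$ be minimal at $t_0$. Then $|t-t_0|\ls r(t)^{3/2}$, that is, $w\ls|t-t_0|^{-1/3}$.
\end{lemma}

\begin{proof}
For $r_0$ small, $\frac{d^2}{dt^2}\frac{r^2}2=\frac\mu r+O(1)\ge\frac{\mu}{2r}$. So $r$ increases with $|t-t_0|$ on each side of $t_0$. Two integrations give $r(t)^2\ge\mu(t-t_0)^2/(2r(t))$.
\end{proof}

For $x\ne0$ write $r=|x|$ and $p=x\cdot v$. We introduce the elements $\cI=(\cH,A,L,\Theta)$:
\[
\cH=\frac{|v|^2}2-\frac\mu r,\qquad L=x\wedge v,\qquad A=v\wedge L-\frac{\mu x}r,\qquad\Theta=p\,(\mu r+|L|^2).
\]
The Kepler flow conserves $\cH$, $A$ and $L$. Along it $\dot r=p/r$ and $\dot p=2\cH+\mu/r$. We also have the identities
\begin{gather}
p^2+|L|^2=2\mu r+2\cH r^2,\qquad|A|^2=\mu^2+2\cH|L|^2,\label{id1}\\
|A|^2x=(|L|^2-\mu r)A+p\,L\wedge A,\qquad r^2v=p\,x+L\wedge x.\label{id2}
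\end{gather}
It follows that, along the Kepler flow,
\begin{equation}\label{clock}
\dot\Theta=\Sigma:=3\mu^2+\cH\,(4\mu r+2|L|^2).
\end{equation}
Thus $\Theta$ is a clock which stays regular at a collision. For $\cH=0$ this is Barker's equation.

We say that $\varphi$, smooth on $\{x\neq0\}$, has degree $j$ if $\varphi(sx,s^{-1/2}v)=s^j\varphi(x,v)$ for $s>0$. The degrees of $\cH,A,L,\Theta$ are $-1,0,\frac12,\frac32$. For two points $(x_i,v_i)$, $i=1,2$, let $\delta$ denote the first value minus the second, and put
\begin{gather*}
R=\max(r_1,r_2),\qquad\bw=\min(r_1,r_2)^{-1/2},\\
\Delta=R|\delta\cH|+|\delta A|+R^{-1/2}|\delta L|+R^{-3/2}|\delta\Theta| .
\end{gather*}

\begin{lemma}\label{lem:invert}
Assume $r_i|\cH_i|\le\mu/16$ for $i=1,2$. If $\varphi$ has degree $j$, then $|\delta\varphi|\ls\max(r_1^j,r_2^j)\,\Delta$. In particular $|\delta x|\ls R\Delta$ and $|\delta v|\ls\bw\Delta$.
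\end{lemma}

\begin{proof}
By scaling we may take $R=1$. Since $|\varphi(x_i,v_i)|\ls r_i^j$, we may assume that $\Delta$ is small. Then both $|\cH_i|$ are at most $\mu/8$. By \eqref{id1}, $p_i$, $L_i$ and $A_i$ are bounded, $|A_i|^2\ge7\mu^2/16$, and
\[
\delta r=\kappa\,(p_1+p_2)\,\delta p+O(\Delta),\qquad\kappa^{-1}=2\mu+2\cH_1(r_1+r_2)\ge\tfrac32\mu .
\]
Therefore
\[
2\,\delta\Theta=\big[\mu(r_1+r_2)+|L_1|^2+|L_2|^2+\mu\kappa(p_1+p_2)^2\big]\,\delta p+O(\Delta).
\]
The bracket is at least $\mu$, so $|\delta p|+|\delta r|\ls\Delta$. In particular both radii exceed $1/2$. Now \eqref{id2} gives $|\delta x|+|\delta v|\ls\Delta$, and $\varphi$ is Lipschitz on the compact set in which the two points lie.
\end{proof}

\subsection{Comparison of two trajectories}

Take two solutions as in Lemma~\ref{lem:structure} on $[0,T]$, $T\le1$, indexed by $i=1,2$. Let $(X_i,V_i)$ be a trajectory of the $i$-th solution. We assume that $0<|X_i-\xi^i_\alpha|\le r_0$ on $[0,T]$, for the same attractive charge $\alpha$. Set
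\[
x_i=X_i-\xi_\alpha^i,\qquad v_i=V_i-\eta_\alpha^1 .
\]
Both velocities are measured in the \emph{first} frame, so that $\delta v=\delta V$. Then
\begin{equation}\label{pair}
\dot x_1=v_1,\qquad\dot x_2=v_2+\delta\eta_\alpha,\qquad\dot v_i=-\mu K(x_i)+g_i .
\end{equation}
The $g_i$ are bounded, $g_1=G^1(x_1,t)$, and the accelerations of the charges cancel in $\delta g$. We have $|\cH_1|\ls1$ and $|\cH_2|\ls r_2^{-1/2}$, so Lemma~\ref{lem:invert} applies if $r_0$ is small.

Let $\Lambda$ be a large parameter, and put
\[
\zeta(t)=\sum_\beta\big(|\delta\eta_\beta|+\Lambda|\delta\xi_\beta|\big),\qquad S=|\delta E(X_1)|+|\delta E(X_2)| .
\]
We apply \eqref{loglip} to the solution for which $r_i=R$, and get
\begin{equation}\label{dg}
|\delta g|\ls\Lambda R^{1/2}\Delta+R^{-1/2}(\zeta+e^{-\Lambda})+S .
\end{equation}
Let $t_1$ be a minimum point of $r_1$, and let $g_*=g_1(t_1)$. By \eqref{holder} and Lemma~\ref{lem:passage},
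\begin{equation}\label{gstar}
|g_1-g_*|\ls R^{1/2}.
\end{equation}
With $\varrho=\max(R,\Lambda^{-2/3})$ and $\omega=\varrho^{5/4}$, we measure the discrepancy by $d=d_H+d_0$, where
\[
d_H=\omega|Z|,\quad Z=\delta\cH-g_*\cdot\delta x,\qquad d_0=\varrho^{1/4}|\delta A|+\varrho^{-1/4}|\delta L|+\varrho^{-5/4}|\delta\Theta| .
\]
We also need the weights
\[
\kappa_x=1+\Lambda^{-5/6}\bw,\qquad\kappa_v=\bw^{3/2}+\Lambda^{-5/6}\bw^4 .
\]

\begin{prop}\label{prop:compare}
There is $C_0$, independent of $T$, $\Lambda$ and the trajectories, with the following property. Set
\begin{equation}\label{D}
D(t)=\Lambda^{1/3}\Big(e^{C_0\Lambda t}\big(d(0)+e^{-\Lambda/2}\big)+\int_0^te^{C_0\Lambda(t-s)}(\kappa_xS+\kappa_v\zeta)(s)\,ds\Big).
\end{equation}
Then, for $\Lambda$ large,
\begin{equation}\label{compare}
\min(d,\varrho^{1/4})\ls D,\qquad|\delta x|\ls\kappa_xD,\qquad|\delta V|\ls\kappa_vD .
\end{equation}
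\end{prop}

\begin{proof}
The term $R|g_*\cdot\delta x|\ls R^2\Delta$ can be absorbed for $r_0$ small. Hence
\begin{equation}\label{Delta}
\Delta\ls\omega^{-1}R\,d_H+\omega R^{-3/2}d_0\ls\omega R^{-3/2}d .
\end{equation}
Lemma~\ref{lem:invert} gives $|\delta x|\ls\omega R^{-1/2}d\ls\kappa_xd$ and $|\delta V|\ls\kappa_vd$. We also have the trivial bounds $|\delta x|\ls\varrho^{1/4}$ and $|\delta V|\ls\bw\le\kappa_v\varrho^{1/4}$. So only the first inequality in \eqref{compare} needs proof.

Since $|\dot R|\ls R^{-1/2}$, we have $|\dot\varrho|\ls\Lambda\varrho$. On the other hand $e^{-C_0\Lambda t}D$ is nondecreasing. For $C_0$ large it therefore suffices to prove $d\ls D$ up to the first time at which $d\ge c\varrho^{1/4}$. If $c$ is small, then before that time $R\ge\Lambda^{-2/3}$ implies $|\delta x|\le R/2$. Consequently
\begin{equation}\label{comparable}
\bw\ls R^{-1/2}\ \text{ if }R\ge\Lambda^{-2/3},\qquad\omega\bw\ls\kappa_x,\qquad\omega\bw^4\ls\kappa_v .
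\end{equation}
Put
\[
\Gamma=\Lambda+\Lambda^{1/3}\bw^2,\qquad\tilde S=\kappa_xS+\kappa_v\zeta+e^{-\Lambda/2}\bw^2 .
\]
By Lemma~\ref{lem:passage}, for every interval $J$,
\begin{equation}\label{Gamma}
\int_J\bw^2\ls|J|^{1/3},\qquad\int_J\Gamma\ls\Lambda|J|+(\Lambda|J|)^{1/3}.
\end{equation}

\emph{The elements $A$, $L$, $\Theta$.} Let $\varphi$ be one of them, of degree $j\ge0$. By \eqref{pair},
\[
\frac d{dt}\delta\varphi=\delta(\nabla_v\varphi)\,g_1+\nabla_v\varphi(x_2,v_2)\,\delta g-\nabla_x\varphi(x_2,v_2)\,\delta\eta_\alpha ,
\]
with the additional term $\delta\Sigma$ when $\varphi=\Theta$. The degrees of $\nabla_v\varphi$ and $\nabla_x\varphi$ are $j+\frac12$ and $j-1$. Since $\cH_1$ is bounded,
\[
|\delta\Sigma|\ls R|\delta\cH|+R\Delta\ls R|Z|+R\Delta .
\]
Multiplying by the weight $\varrho^{1/4-j}$, we find
\[
\dot d_0\ls\Lambda d+\varrho^{1/4}R^{1/2}\big(\Delta+|\delta g|\big)+\omega\bw^4\zeta+\omega^{-1}R\big(|Z|+\Delta\big).
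\]
Insert \eqref{dg} and \eqref{Delta}. The coefficient of $d$ is then bounded by a multiple of
\[
\Lambda+\varrho^{3/2}R^{-1}+\Lambda\varrho^{3/2}R^{-1/2}+\varrho^{-3/2}+R^{-1/2}\ls\Gamma .
\]
Using \eqref{comparable} for the other terms, we obtain
\begin{equation}\label{d0}
\dot d_0\ls\Gamma d+\tilde S .
\end{equation}

\emph{The energy.} We have
\[
\dot Z=\delta v\cdot(g_1-g_*)+v_2\cdot\delta g+\big(g_*-\mu K(x_2)\big)\cdot\delta\eta_\alpha .
\]
Where $\bw^2>e^\Lambda$, we bound the first two terms by $C\bw\le Ce^{-\Lambda/2}\bw^2$. Elsewhere we use \eqref{dg}, \eqref{gstar} and \eqref{Delta}, which give
\[
\dot d_H\ls\Lambda d+\Lambda\omega\bw R^{1/2}\Delta+\tilde S\ls\Lambda d+\Lambda R^{3/2}\bw\,d_H+\Lambda\omega^2R^{-1}\bw\,d_0+\tilde S .
\]
If $R\ge\Lambda^{-2/3}$, the last two coefficients are $O(\Lambda)$ by \eqref{comparable}. If $R<\Lambda^{-2/3}$, the first is at most $\bw$. The second then equals $\Lambda^{-2/3}R^{-1}\bw$, which is at most $\Gamma$ unless $R<\Lambda^{-2}$.

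By Lemma~\ref{lem:passage}, the times with $R<\Lambda^{-2}$ lie in one interval $J_0$ of length $O(\Lambda^{-3})$. Thus
\begin{equation}\label{dH}
\dot d_H\ls\Gamma d+B\,d_0+\tilde S,\qquad B=\Lambda^{-2/3}\min(\bw^3,e^{3\Lambda/2})\,\mathbf 1_{J_0}.
\end{equation}
The same lemma gives $\int B\ls\Lambda^{1/3}$, and \eqref{Gamma} gives $\int_{J_0}\Gamma\ls\Lambda^{-2/3}$.

\emph{Conclusion.} The large coefficient $B$ acts only on $d_0$, which hardly changes during $J_0$. Let $t_-=\inf J_0$ and $t\in J_0$. Put $M=\sup_{[t_-,t]}d$ and $M_0=d(t_-)+\int_{t_-}^t\tilde S$. By \eqref{d0}, $d_0\ls M_0+\Lambda^{-2/3}M$ on $[t_-,t]$. Then \eqref{dH} gives
\[
M\ls\Lambda^{1/3}M_0+\Lambda^{-1/3}M,\qquad\text{hence}\qquad M\ls\Lambda^{1/3}M_0 .
\]
Before and after $J_0$ we apply Gronwall's lemma, using $\int_J\Gamma\ls1+\Lambda|J|$. This gives $d\ls D$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique} completed}

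Consider two strong solutions with the same data. By Lemma~\ref{lem:structure} the hypothesis on $h$ persists in time. It is therefore enough to show that they agree on a short interval $[0,T]$. We label the trajectories of both solutions by their initial point, and put $d\nu=f_0\,dx\,dv$.

By \eqref{vir1}, trajectories move by $O(T^{1/2})$. We take $T$ so small that each $X_i-\xi^i_\alpha$ moves by less than $r_0/8$. Let $\Omega_\alpha$ be the set of labels which start within $r_0/2$ of $\xi_{\alpha0}$; it is $\nu$-negligible for a repulsive charge. Let $\Omega_0$ be the set of the other labels.

On $\Omega_\alpha$, Proposition~\ref{prop:compare} applies with $d(0)=0$. On $\Omega_0$ the trajectories stay at distance at least $r_0/4$ from the charges. There we set $\bw=1$ and apply Gronwall's lemma to $|\delta X|+|\delta V|$, using \eqref{loglip}. After enlarging $C_0$, independently of $T$, we have for almost all labels
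\begin{equation}\label{all}
|\delta X|\ls\kappa_xD+\Lambda^{-1}\zeta,\qquad|\delta V|\ls\kappa_vD,
\end{equation}
where $D$ is given by \eqref{D} with $d(0)=0$. Note that $\int\bw^3d\nu\ls1$, because $\rho\ls w$ for each solution. Let $\cG$ be the set of labels for which $\bw^2\le e^\Lambda$ on $[0,T]$.

\begin{lemma}\label{lem:weights}
Let $I\subset[0,T]$ be an interval of length $1/\Lambda$. Then
\[
\int_{\cG^c}\bw\,d\nu\ls e^{-\Lambda/2},\qquad\int_I\kappa_x^2\,\bw\,dt\ls\Lambda^{-2/3}\quad\text{on }\cG .
\]
Moreover the operator $\phi\mapsto\int_I\kappa_v\phi\,dt$, from $L^2(I)$ to $L^2(\cG,\nu)$, has norm $O(\Lambda^{-1/3})$.
\end{lemma}

\begin{proof}
The labels in $\Omega_0$ satisfy these bounds trivially. By Lemma~\ref{lem:passage}, $\int_I\bw\ls\Lambda^{-2/3}$, and $\int_I\bw^3\ls\Lambda$ on $\cG$. This gives the second bound.

Fix one of the solutions and a time $t$. For $s\le s'\le r_0$ we claim that
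\begin{equation}\label{flux}
\nu\big(\Omega_\alpha\cap\{r(t)\le s',\ \textstyle\min_{[0,T]}r\le s\}\big)\ls s\,s'^{3/2}.
\end{equation}
Indeed, $r^{3/2}$ is uniformly Lipschitz in time. So each of these trajectories spends a time $\gtrsim\min(s^{3/2},T)$ in $\{r\le2s\}$. By Lemma~\ref{lem:passage}, it does so within a fixed window around $t$, of length $O(\min(s'^{3/2},T))$. The mass of $\{r\le2s\}$ is $O(s^{5/2})$ at all times, and \eqref{flux} follows by Fubini's theorem.

With $s'=r_0$ we get $\nu(\cG^c)\ls e^{-\Lambda}$. The first bound follows by Cauchy-Schwarz.

The kernel $\bw^{3/2}$ has Hilbert-Schmidt norm $O(\Lambda^{-1/2})$. Since $\bw^4\le r_1^{-2}+r_2^{-2}$, it remains to show that the kernel $w^4$ of a single solution has norm $O(\Lambda^{1/2})$. Let $w_*$ be the maximum of $w$ along the trajectory. Lemma~\ref{lem:passage} gives $\int w^4dt\ls w_*$, so
\[
\int_{\cG\cap\Omega_\alpha}\Big(\int_Iw^4\phi\,dt\Big)^2d\nu\ls\int_I\phi(t)^2\int_{\cG\cap\Omega_\alpha}w(t)^4w_*\,d\nu\,dt .
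\]
By \eqref{flux}, the inner integral is bounded by a multiple of $\sum(s/s')^{1/2}$, where the sum runs over dyadic $e^{-\Lambda}\le s\le s'\le r_0$. This sum is $O(\Lambda)$.
\end{proof}

\emph{The fields.} Put $y(t)^2=\int\bw|\delta X|^2d\nu$. For smooth $\phi$ one has the classical inequality
\[
|\phi(x)-\phi(x')|\ls|x-x'|\big(\mathcal M|\nabla\phi|(x)+\mathcal M|\nabla\phi|(x')\big),
\]
where $\mathcal M$ is the Hardy-Littlewood maximal operator; see \cite{CD} for its use with flows. By Cauchy-Schwarz, the bounds $\rho\ls w$ and the $L^2$ boundedness of $\mathcal M$, we get $|\int\phi\,\delta\rho|\ls y\|\nabla\phi\|_2$. Hence $\|\delta E\|_2\ls y$, and so
\begin{equation}\label{loeper}
\int\frac{S^2}{\bw}\,d\nu\ls y^2 .
\end{equation}

\emph{The charges.} The singular forces cancel in the momentum balance:
\begin{multline*}
\frac d{dt}\Big(m_\alpha\eta_\alpha+\int_{\Omega_\alpha}V\,d\nu\Big)=\int_{\Omega_\alpha}\Big(\sigma E+\sum_{\beta\ne\alpha}F_\beta\Big)(X)\,d\nu\\
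-\int_{\Omega_\alpha^c}F_\alpha(X)\,d\nu+\sigma\sum_{\beta\ne\alpha}q_\alpha q_\beta K(\xi_\alpha-\xi_\beta).
\end{multline*}
Except in $E$, the kernel is evaluated here at distance at least $r_0/4$ from the origin, where it is Lipschitz. We subtract the identities for the two solutions, and use \eqref{loglip} and \eqref{loeper}:
\begin{equation}\label{momentum}
|\delta\eta_\alpha(t)|\ls\int|\delta V(t)|\,d\nu+\int_0^t\big(\Lambda y+\Lambda^{-1}\zeta+e^{-\Lambda}\big)\,ds .
\end{equation}

\emph{Closing the estimates.} Take $\Lambda T$ to be an integer, and let $I_j=[(j-1)/\Lambda,j/\Lambda]$ for $1\le j\le\Lambda T$. With $n=C_0+1$, put
\[
\|\phi\|_*^2=\int_0^Te^{-2n\Lambda t}\phi^2\,dt,\qquad\mathcal D^2=\sum_je^{-2nj}\|D(j/\Lambda)\|^2_{L^2(\cG,\nu)} .
\]
Note that $\|\int_0^t\phi\|_*\le\Lambda^{-1}\|\phi\|_*$. By Lemma~\ref{lem:weights}, Cauchy-Schwarz and \eqref{loeper},
\[
\Big\|\int_{I_j}(\kappa_xS+\kappa_v\zeta)\,dt\Big\|_{L^2(\cG,\nu)}\ls\Lambda^{-1/3}\big(\|y\|_{L^2(I_j)}+\|\zeta\|_{L^2(I_j)}\big).
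\]
Inserting this in \eqref{D} and using Young's inequality for sequences, we get
\begin{equation}\label{loop}
\mathcal D\ls\|y\|_*+\|\zeta\|_*+\Lambda^{1/3}e^{-\Lambda/2}.
\end{equation}

In the other direction, $D\le D(j/\Lambda)$ on $I_j$. On $\cG$ we use \eqref{all} and Lemma~\ref{lem:weights}, with the adjoint operator for $\delta V$. On $\cG^c$ we use $|\delta X|\ls1$ and $|\delta V|\ls\bw$. This gives
\[
\|y\|_*\ls\Lambda^{-1/3}\mathcal D+\Lambda^{-1}\|\zeta\|_*+e^{-\Lambda/4},\qquad
\Big\|\int|\delta V|\,d\nu\Big\|_*\ls\Lambda^{-1/3}\mathcal D+e^{-\Lambda/2}.
\]
Since $\Lambda\|\delta\xi_\alpha\|_*\le\|\delta\eta_\alpha\|_*$, these bounds and \eqref{momentum} imply, for large $\Lambda$,
\[
\|y\|_*+\|\zeta\|_*\ls\Lambda^{-1/3}\mathcal D+e^{-\Lambda/4}.
\]
Together with \eqref{loop} this yields $\|y\|_*+\|\zeta\|_*\ls e^{-\Lambda/4}$. Therefore
\[
\int_0^T\Big(y^2+\sum_\alpha|\delta\eta_\alpha|^2\Big)dt\ls e^{(2nT-1/2)\Lambda}.
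\]
The left side does not depend on $\Lambda$, and $n$ does not depend on $T$. We choose $T<1/(4n)$ and let $\Lambda\to\infty$. The charges and almost all trajectories of the two solutions coincide on $[0,T]$, hence so do the solutions. \qed

\section{The case of smooth data}\label{sec:classical}

Some trajectories may hit an attractive charge, so regularity does not follow from the usual theory of characteristics.

\begin{thm}\label{thm:classical}
Let $0\le f_0\in C^1_c(\R^6)$ vanish for $x$ near the points $\xi_{\alpha0}$. Then the solution $f$ of Theorem~\ref{thm:unique} is of class $C^1$ on
\[
\cO=\{(x,v,t):\ 0\le t<T^*,\ x\ne\xi_\alpha(t)\text{ for all }\alpha\}.
\]
Moreover $\nabla_xE$ is continuous away from the charges, and \eqref{system} holds pointwise.
\end{thm}

\begin{proof}
We restrict to $t\le T<T^*$ and to a fixed range of energies, larger than that of the plasma. We take $r_0$ below the initial distance from the plasma to the charges. In this proof $\gamma\in(0,1/2]$ is an exponent which may be decreased finitely many times.

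Call a trajectory \emph{complete} if it avoids the charges on all of $[0,T]$. The points of complete trajectories form a relatively open set $\cO'\subset\cO$. Away from the charges the vector field is log-Lipschitz and divergence free, so the flow preserves Lebesgue measure. By Proposition~\ref{prop:static} and the local integrability of $wr^{-2}$, almost every maximal trajectory has $\int r^{-2}dt<\infty$. On such a trajectory $V$ is bounded, hence so is $1/r$, and the trajectory is complete. Thus $\cO'$ has full measure at each time, and on $\cO'$ we may take $f=f_0(X(0),V(0))$.

\medskip\noindent\emph{Step 1: H\"older continuity.}
For two points at the same time, let $\dist=|\delta\cI|$ if both lie within $r_0$ of the same attractive charge. Otherwise let $\dist=|\delta x|+|\delta v|$. By Lemma~\ref{lem:invert} the two expressions are comparable when both radii lie in $[r_0/8,r_0]$.

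Near a charge, $|\delta x|\ls\min(R,R^{-1/2}\dist)\le\dist^{2/3}$, and in the same way $|\delta x|\ls d^{2/3}$. For values at most $1$, we thus have $d\ls\Lambda\,\dist^{2/3}$ and $\dist\ls\Lambda d^{2/3}$.

Apply Proposition~\ref{prop:compare} to two close complete trajectories of our solution, so that $S=\zeta=0$. We use a time interval of length at most $1/(4C_0)$, and choose $\Lambda$ by $e^{-\Lambda/2}=\dist(0)^{2/3}$. Then $D\ls\Lambda^{4/3}e^{-\Lambda/4}$, which is much smaller than $\varrho^{1/4}$. Hence $d\ls D$, and $\dist(t)\ls\dist(0)^\gamma$. Away from the charges the same bound follows from \eqref{loglip}. Finitely many short steps, in either direction of time, give
\begin{equation}\label{flowholder}
\dist(t)\ls\dist(t')^\gamma\qquad(t,t'\in[0,T])
\end{equation}
whenever $\dist(t')$ is small.

It follows that $|\delta f|\ls\dist^\gamma$. Since $f$ is constant along trajectories, it extends to a locally H\"older function on $\cO$. Hence $\rho$ is locally H\"older, and $\nabla_xE$ is continuous, away from the charges. In particular $f\in C^1(\cO')$.

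\medskip\noindent\emph{Step 2: the field near an attractive charge.}
Put $\hat\rho(x,t)=\rho(\xi_\alpha(t)+x,t)$ for $r=|x|\le r_0/2$. Along a trajectory $|\dot\cI|\ls w$, so $\cI$ changes by $O(|t-t'|^{2/3})$. At fixed $v$ we have $|\nabla_x\cI|\ls r^{-2}$. The velocity support has volume $O(w)$. Step 1 therefore gives
\begin{gather*}
|\hat\rho(x,t)-\hat\rho(x,t')|\ls r^{-1/2}|t-t'|^\gamma,\\
|\hat\rho(x,t)-\hat\rho(x',t)|\ls r^{-3}|x-x'|^\gamma\qquad(|x-x'|\le r/2).
\end{gather*}
Let $R\le r_0$ and $|t-t'|\ls R^{3/2}$, and write $G'=G(\cdot,t)-G(\cdot,t')$. We claim that
\begin{equation}\label{Gbetter}
\begin{gathered}
|G'|\ls R^{1/2+\gamma}\quad\text{for }|x|\le R,\\
|\nabla G'|\ls R^{-1/2+\gamma},\qquad|\nabla G|\ls R^{-1}\quad\text{for }R/2\le|x|\le R .
\end{gathered}
\end{equation}
Only small $R$ matters. In the frame of the charge, $E-E^s$ changes by $O(s^{1/2}R^{3\gamma/2})$ between $t$ and $t'$. By \eqref{Es}, $E^s$ changes by $O(R^{3/2}/s)$. These bounds hold also at $x=0$, and so they cover $\dot\eta_\alpha$. The choice $s=R^{1-\gamma}$ gives the first estimate.

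For the gradients, the plasma outside $B(\xi_\alpha,r_0/4)$ and the other charges contribute $O(1)$. We split the remaining singular integral at distance $R^{3/\gamma}$ from $x$. The inner principal value is $O(1)$, by the H\"older bound in $x$. The outer part and the local term are $O(R^{-1/2}|\log R|)$ for $G$, and $O(R^{-1/2+3\gamma/2}|\log R|)$ for $G'$. This proves \eqref{Gbetter}.

\medskip\noindent\emph{Step 3: crossing an encounter.}
Let two complete trajectories stay within $r_0$ of $\xi_\alpha$ during an interval, and let $t_1$ be a minimum point of $r_1$. Write $G(\cdot,t_1)=-\nabla\phi$ with $\phi(0)=0$, and set $\cJ=(\cH+\phi,A,L,\Theta)$. Along both trajectories $\dot\cJ=\cR(x,v,t)$, where
\[
\cR=\big(v\cdot G',\ \nabla_vA\,G,\ \nabla_vL\,G,\ \Sigma+\nabla_v\Theta\cdot G\big),\qquad G'=G(\cdot,t)-G(\cdot,t_1).
\]
Since $|\delta\phi|\ls|\delta x|$, we have $\Delta\ls R^{-3/2}|\delta\cJ|$, as in \eqref{Delta}. By Lemma~\ref{lem:passage}, \eqref{Gbetter} applies. Treating separately the cases $|\delta x|\le R/2$ and $|\delta x|>R/2$, we get $|\delta G'|\ls R^{1/2+\gamma}\Delta$ and $|\delta G|\ls\Delta$. Lemma~\ref{lem:invert} now gives
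\begin{equation}\label{lip}
|\delta\cR|\ls\big(\bw R^{1/2+\gamma}+R^{1/2}\big)\Delta+R|\delta\cJ|\ls\bw^{3-2\gamma}|\delta\cJ| .
\end{equation}
The time integral of $\bw^{3-2\gamma}$ is bounded. So $|\delta\cJ|$ changes by at most a bounded factor during the encounter.

These inequalities are pointwise in the two phase points. Letting the points merge, we see that the differential $\nabla\cJ$ in $(x,v)$ is injective. If $z$ solves the linearized equation along a complete trajectory, then $Y=\nabla\cJ\,z$ solves
\begin{equation}\label{linear}
\dot Y=\mathcal B(t)Y,\qquad\mathcal B=\nabla\cR\,(\nabla\cJ)^+,\qquad|\mathcal B(t)|\ls|t-t_1|^{-1+2\gamma/3},
\end{equation}
where $^+$ denotes the Moore-Penrose inverse.

\medskip\noindent\emph{Step 4: conclusion.}
Fix a point of $\cO$ at time $t_*$, and let points of $\cO'$ tend to it. By \eqref{flowholder}, the positions along their trajectories converge uniformly to a curve $X_*$, independent of the sequence. The velocities converge locally uniformly away from the times at which $X_*$ meets a charge. By Lemma~\ref{lem:passage} there are finitely many such times. If $0$ is one of them, $f$ vanishes near our point. Otherwise we enclose each such time $s_*<t_*$ in a short interval, at whose ends $X_*$ is away from the charges.

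We use \eqref{lip} in these intervals, and the $C^1$ regularity of the force outside them. This shows that $f$ is Lipschitz in $(x,v)$ near our point.

In each interval the times $t_1$ of closest approach tend to $s_*$, and the matrices $\mathcal B(t)$ converge for every $t\ne s_*$. By \eqref{linear} they are uniformly integrable, so they converge in $L^1$. At the ends of the interval, $\nabla\cJ$ and $(\nabla\cJ)^+$ converge. Hence the Jacobian matrices of the flow across the interval converge. The same is clear between the intervals.

Thus $\nabla_{x,v}f$ extends continuously from $\cO'$ to $\cO$. Since $f$ is locally Lipschitz in $(x,v)$ and $\cO'$ has full measure at each time, this extension is its gradient. The Vlasov equation then shows that $\partial_tf$ is continuous too.
\end{proof}

\section{Final remarks and comments}\label{sec:final}

Two features of the statements cannot be improved. The alternative \eqref{alternative} is needed without \eqref{sign}: already for $f_0=0$, two mutually attracting particles released from rest collide in finite time. The exponent $1/2$ in Theorem~\ref{thm:unique} is attained by the admissible datum $f_0=\mathbf 1_{\{|h|\le1,\ |x-\xi_{\alpha0}|\le\lambda\}}$ at an attractive charge.

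\medskip

We do not claim that the double exponential bound, or the condition $k>5/2$, is optimal. For a single repulsive charge and $\sigma=1$, Wang \cite{Wa} obtains existence for every $k>1$ in our normalization, with polynomial growth of the moments. That proof relies on the sign of the interaction.

\medskip

Finally, we have not proved uniqueness for all the data of Theorem~\ref{thm:exist}. If $h$ is unbounded below, some particles revolve arbitrarily many times around a charge in any time interval. The argument of Section~\ref{sec:unique`, which follows each particle through at most one encounter, then no longer applies. Some restriction on the tails is to be expected, since nonuniqueness for bounded data of finite energy has recently been shown even without charges \cite{NU}. Whether uniqueness holds for every bounded, compactly supported $f_0$ remains open.

\end{document}
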